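\documentclass[12pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\swapnumbers
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{question}[thm]{Question}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\FF}{\mathbb F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cD}{\mathcal D}
\newcommand{\fL}{\mathfrak L}
\newcommand{\fl}{\mathfrak l}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\SL}{SL}

\begin{document}
\title{Equidistribution of special points on products of modular curves, with an almost polynomial rate.}
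\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $x$ be a point of $\CC^n$ whose coordinates are singular moduli. Let $m$ be the smallest among the absolute discriminants of its coordinates and the degrees of isogenies between two of them. We prove that the Galois conjugates of $x$ are equidistributed for the hyperbolic measure with error $O(m^{-c/\log\log m})$, at all scales down to $m^{-c}$. We also prove an upper bound with a true power saving (Thm.~\ref{upper}). Both results are quantitative forms of the Andr\'e--Oort theorem for $\CC^n$. They need no condition on the CM fields, the conductors, or the splitting of primes.
\end{abstract}

\section{Introduction.}
The purpose of this article is to turn the Andr\'e--Oort theorem for products of modular curves into an equidistribution theorem with an almost polynomial error term. That theorem says that the Zariski closure of a set of special points is a finite union of special subvarieties. It was obtained by Edixhoven \cite{Edixhoven} under the generalized Riemann hypothesis (GRH), and by Pila \cite{Pila} unconditionally. We replace the Zariski topology by the Archimedean one, and measure how well a single Galois orbit fills the space. Earlier work is discussed at the end of this introduction.

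Let $Y(M)=\Gamma(M)\backslash\HH$. We use the model over $\QQ$ that classifies elliptic curves $E$ with a symplectic isomorphism $\ZZ/M\ZZ\times\mu_M\to E[M]$. So $Y(1)$ is the $j$-line $\CC$, and every product of $n$ modular curves is a quotient of some $Y(M)^n$. We give $Y(M)$ the hyperbolic distance and the hyperbolic probability measure. Products carry the maximum distance and the product measure, written $\vol$. The closed $\delta$-neighborhood of a set $A$ is denoted by $A^\delta$.

\begin{defi}
A point $x$ of $Y(M)^n$ is \emph{special} if the corresponding elliptic curves $E_1,\dots,E_n$ have complex multiplication. Let $D_i$ be the absolute value of the discriminant of $\End(E_i)$. If $i\ne j$ and $E_i$ is isogenous to $E_j$, let $N_{ij}$ be the least degree of an isogeny between them. The $D_i$ and $N_{ij}$ are the \emph{complexities} of $x$. The smallest is denoted by $m(x)$ and the largest by $D(x)$.
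\end{defi}

Thus $m(x)$ tends to infinity along a sequence exactly when each proper special subvariety contains only finitely many of its terms. Fix $n$, $M$ and a number field $F$, and let $\mu_x$ be the uniform probability measure on the conjugates of $x$ over $F$. In the next three statements $c>0$ depends only on $n$, and $C$ only on $n$, $M$ and $F$.

\begin{thm}\label{main}
Let $x\in Y(M)^n$ be special, with $m=m(x)\ge3$. For every bounded Lipschitz function $f$ on $Y(M)^n$,
\[
\Bigl|\int f\,d\mu_x-\int f\,d\vol\Bigr|\le C\Bigl(\|f\|_\infty\,m^{-c/\log\log m}+\Lip(f)\,m^{-c}\Bigr).
\]
\end{thm}

\begin{thm}\label{upper}
Let $x\in Y(M)^n$ be special, let $m=m(x)$, and put $\delta=m^{-c}$. For every subset $A$ of $Y(M)^n$,
\[
\mu_x(A)\le C\bigl(\vol(A^\delta)^c+m^{-c}\bigr).
\]
\end{thm}

\begin{cor}\label{hyper}
Let $M=1$, and let $V\subset\CC^n$ be a hypersurface of degree $d$ with arbitrary complex coefficients. For every special $x$ and every $\delta\ge0$ we have $\mu_x(V^\delta)\le Cd^c\bigl(\delta+m(x)^{-c}\bigr)^c$.
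\end{cor}

If $V$ is defined over $F$ and contains $x$, then $\mu_x(V)=1$. So the case $\delta=0$ says that the special points of $V$ lie on finitely many special hypersurfaces, and the Andr\'e--Oort theorem follows by the usual induction on the dimension. Theorem~\ref{main} also shows that the conjugates of $x$ come within distance $m^{-c}$ of every point outside a set of measure $O(m^{-c/\log\log m})$.

We use one recent result: no Dirichlet $L$-function vanishes in $\operatorname{Re}s>7/8$ \cite[Thm.~1.1]{QRH}. It enters only in Proposition~\ref{primes}, where any fixed abscissa less than $1$ would serve.

\begin{question}
Can $m^{-c/\log\log m}$ be replaced by $m^{-c}$? No bound better than a power of $m$ is possible (Section~\ref{end}), so Theorem~\ref{upper} has the best possible shape, but Theorem~\ref{main} may not. We do not answer this question. Our loss occurs in Section~\ref{equi}, and reflects the fact that an integer $L$ has at most $L^{O(1/\log\log L)}$ divisors.
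\end{question}

For $n=1$, equidistribution with a power saving goes back to Duke \cite{Duke}. For two coordinates in one Galois orbit, equidistribution is the mixing conjecture of Michel and Venkatesh \cite{MV}. Khayutin \cite{Khayutin} proved it, also for more coordinates, assuming two fixed split primes and the absence of exceptional zeros. His result has no rate. Blomer, Brumley and Khayutin \cite{BBK} obtained a rate for $n=2$ that saves a power of the logarithm of the discriminant. They assume GRH and the Ramanujan conjecture, and on the modular curve they treat the discrete spectrum. Recently K.-S.~Kim \cite{Kim} proved the mixing conjecture for all orders, again without a rate. As far as we know, no general rate better than logarithmic was available, even for $n=2$ and under GRH.

Several of our tools come from these works. As in \cite{Edixhoven}, the Galois action at small split primes is compared with Hecke correspondences. Counting pairs of nearby conjugates is Linnik's method; see \cite{ELMV}. The treatment of short isogenies inside $Y_0(N)$ is in the spirit of \cite{EMV}. The matrix of cross pairings in Section~\ref{count}, and the use of a square determinant to get past half of the maximal entropy, are due to W.~Kim, Wieser and Yang \cite{KWY}. Averaging over products of many split primes supplied by \cite{QRH}, and using Rankin--Selberg bounds in place of the Ramanujan conjecture, both appear in \cite{Kim}.

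The rate comes from a squaring procedure (Lemma~\ref{square}). It transports a concentration of the orbit from any scale to a polynomial scale, at a polynomial cost. At that scale the losses $D^\eps$ in Linnik's method are harmless. The other new steps are a count by Kloosterman sums and a square sieve \cite{HB}, the passage from two coordinates to many, and the reduction in Section~\ref{end} to complexities of comparable size.

\section{Neighborhoods and Hecke correspondences.}
For coprime $W$ and $L$, let $Y(W,L)$ be the quotient of $\HH$ by $\Gamma(W)\cap\Gamma_0(L)$. Its points are triples $(E,\alpha,H)$, with $\alpha$ a level $W$ structure and $H$ a cyclic subgroup of order $L$. Put $Y_0(L)=Y(1,L)$ and $\psi(L)=[\SL_2(\ZZ):\Gamma_0(L)]$. Forgetting part of the level structure maps the $\delta$-neighborhood of a set onto that of its image. It multiplies the volume of a set by at most the degree of the map.

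\begin{lem}\label{doubling}
For $A\subset Y(W,L)^r$ and $0<\delta\le\delta'\le4$ we have $\vol(A^{\delta'})\ll_r(\delta'/\delta)^{2r}\vol(A^\delta)$.
\end{lem}
\begin{proof}
Lift the indicator function of $A^\delta$ to $\HH^r$ and average it over balls of radius $2\delta'$. This preserves its integral on the quotient, and the result is $\gg(\delta/\delta')^{2r}$ on $A^{\delta'}$.
\end{proof}

The \emph{height} of a point is the imaginary part of a representative of its image in the standard fundamental domain of $\SL_2(\ZZ)$. Let $y\ge1$. The unit neighborhood of the set of points of height more than $y$ has volume $O(1/y)$. If $\tau\in\HH$ has height at most $y$, then for each $\tau'$ there are $O(y)$ elements $\gamma\in\SL_2(\ZZ)$ with $\dist(\tau,\gamma\tau')\le2$. Hence the ball of radius $1/2$ around $\tau$ in $Y_0(L)$ has volume $\gg1/(\psi(L)y)$.

We fix a smooth point-pair invariant $k\ge0$ on $\HH$, of mass one and supported in distance $1/4$. We write $k*g$ for the result of convolving $g$ with $k$ in every coordinate.

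Let $q$ be prime to $L$, with $q\equiv1\bmod W$. There are two maps $\pi_1,\pi_2\colon Y(W,Lq)\to Y(W,L)$: forget the subgroup of order $q$, or divide by it. Both are $1$-Lipschitz and preserve $\vol$. The normalized Hecke operator $T_q$ is defined by
\[
\langle g,T_qg'\rangle=\int(g\circ\pi_1)(g'\circ\pi_2)\,d\vol .
\]
On products, $\pi_1$, $\pi_2$ and $T_q$ act in all coordinates at once. We need two known facts.

\begin{prop}\label{hecke}
\begin{enumerate}
\item On functions of mean zero in $L^2(Y(W,L)^r)$, the norm of $T_q$ is at most $q^{-1/3}$, once $q$ exceeds an absolute constant.
\item Let $\pi$ be a cuspidal or Eisenstein component of $L^2(Y_0(L))$, with spectral parameter $t_\pi$. For squarefree $q$ prime to $L$, the operator $T_q$ acts on $\pi$ as $\lambda_\pi(q)\sqrt q/\psi(q)$, and
\[
\sum_{q\le X}|\lambda_\pi(q)|^2\ll_\eps X\bigl(XL(1+|t_\pi|)\bigr)^\eps .
\]
\end{enumerate}
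\end{prop}
The first follows from the Kim--Sarnak exponent $7/64$ \cite{KS}. The second is the uniform Rankin--Selberg bound \cite{Iwaniec,Li}; for Eisenstein series it is the divisor bound.

\section{Galois action and small split primes.}\label{galois}
Until the end of Section~\ref{equi} we are given a special point $z$ of $Y(W)^r$, with curves $E_i$, level structures $\alpha_i$ and CM fields $K_i$. Put $m=m(z)$ and $D=D(z)$. We are also given a real number
\[
Q\ge\max(W,\log D,Q_0),
\]
where $Q_0$ is large in terms of $r$. Implied constants may depend on $r$, on $\eps$, and on exponents declared to be fixed.

Let $R=K_1\cdots K_r(\mu_W)$, so that $[R:\QQ]\le Q^2$. Let $\cG=\Gal(R^{\rm ab}/R)$, with its Haar probability measure $\mu$. An imaginary quadratic order $O$ of discriminant $-\Delta$ satisfies $|\Pic(O)|=\Delta^{1/2+o(1)}$ and $|\Pic(O)[2]|=\Delta^{o(1)}$. In particular, $E_i$ has $\gg D_i^{1/2-\eps}Q^{-2}$ conjugates under $\cG$.

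Call a prime \emph{good} if it is odd, splits completely in $R$, and divides no complexity of $z$. A \emph{level} is a product $\fL$ of primes of $R$ lying above distinct good primes. Its norm is always written $L$, and all our levels satisfy $L\le D$. The ideal $\fL\cap\End(E_i)$ has a cyclic kernel $E_i[\fL]$ of order $L$. For $\sigma\in\cG$ put
\[
\tilde\rho_\fL(\sigma)=\bigl(\sigma(E_i,\alpha_i,E_i[\fL])\bigr)_i\in Y(W,L)^r .
\]
Let $\rho_\fL(\sigma)$ be its image in $Y_0(L)^r$. For $J\subset\{1,\dots,r\}$, let $\rho^J_\fL(\sigma)$ be the projection to the coordinates in $J$.

For each good $l$ choose a prime $\fl$ of $R$ above it and a Frobenius element $\mathrm{Fr}_\fl\in\cG$. By the main theorem of complex multiplication \cite[Ch.~5]{Shimura}, $\mathrm{Fr}_\fl$ acts on our data as division by the kernel of $\fl$. As $l\equiv1\bmod W$, division by the kernel of $\fl\bar\fl$ acts trivially. Let $l\neq l'$ be good and prime to $L$, and put $t=\mathrm{Fr}_\fl\mathrm{Fr}_{\fl'}^{-1}$, $q=ll'$ and $\fL'=\fL\,\fl\,\bar\fl'$. Then
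\begin{equation}\label{translate}
\pi_1\tilde\rho_{\fL'}(\sigma)=\tilde\rho_\fL(\sigma),\qquad
\pi_2\tilde\rho_{\fL'}(\sigma)=\tilde\rho_\fL(t\sigma).
\end{equation}
The same holds for $\rho$ and $\rho^J$. It also holds if $E_i$ carries, in addition, a cyclic subgroup of order $N_{ij}$.

\begin{prop}\label{primes}
If $X\ge Q^{40}$ and $L\le D$, then $[X,2X]$ contains at least $X/(Q^2\log X)$ good primes not dividing $L$.
\end{prop}
\begin{proof}
The field $R$ is abelian of degree at most $2^rQ$, and the logarithm of its conductor is $O(Q)$. Apply the explicit formula to its Dirichlet characters. By \cite{QRH}, the sum of $\log l$ over the completely split primes $l$ in $[X,2X]$ is
\[
X/[R:\QQ]+O\bigl(X^{7/8}(Q+\log X)^2\bigr).
\]
Only $O(Q)$ of these primes have to be discarded.
\end{proof}

\section{Concentration.}
Sections \ref{one}--\ref{rule} are devoted to the following theorem. Here we prove the tool that lets us choose the scale at which to work.

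\begin{thm}\label{nc}
There is $\kappa=\kappa(r)>0$ with the following property. Let $S\subset\cG$ be measurable, let $\fL$ be a level, and let $0<\delta\le1$ and $0<a<1$. Suppose that
\[
\max(L,\delta^{-1},a^{-1})\le m^\kappa,\qquad Q\le a^{-\kappa},\qquad\vol\bigl(\rho_\fL(S)^\delta\bigr)\le a .
\]
Then $\mu(S)\le a^\kappa$.
\end{thm}

We shall argue by contradiction. Until the end of Section~\ref{rule}, all objects except $r$ therefore depend on a suppressed index tending to infinity. The symbol $o(1)$ refers to this index, and we pass to subsequences freely.

\begin{defi}
A \emph{concentration} on $J$, at radius $\delta$, is a sequence of triples $(S,\fL,a)$ with $0<a<1$ and
\[
\vol\bigl(\rho^J_\fL(S)^\delta\bigr)\le a,\qquad Q/\mu(S)=a^{-o(1)}.
\]
In particular $a\to0$. The radius is $1$ unless stated otherwise.
\end{defi}

\begin{lem}\label{step}
Let $\mathcal P$ be a set of at least $2/\mu(S)$ good primes not dividing $L$. For $l\ne l'$ in $\mathcal P$, take $t$, $q$, $\fL'$ as in \eqref{translate}, and put $S'=S\cap t^{-1}S$.
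\begin{enumerate}
\item We have $\mu(S')\ge\mu(S)^2/4$ for a proportion at least $\mu(S)^2/4$ of the pairs $(l,l')$.
\item If $g\ge0$, and $g\ge1$ on $\rho^J_\fL(S)^\delta$, then $\vol\bigl(\rho^J_{\fL'}(S')^\delta\bigr)\le\langle g,T_qg\rangle$.
\end{enumerate}
\end{lem}
\begin{proof}
We have $\mu(S')=\mu(\mathrm{Fr}_\fl S\cap\mathrm{Fr}_{\fl'}S)$. Apply the Cauchy--Schwarz inequality to the sum of the indicator functions of the sets $\mathrm{Fr}_\fl S$. It shows that the mean of $\mu(S')$ over $l\ne l'$ is at least $\mu(S)^2/2$, which gives the first claim. By \eqref{translate}, both $\pi_1$ and $\pi_2$ map $\rho^J_{\fL'}(S')^\delta$ into $\rho^J_\fL(S)^\delta$. This gives the second.
\end{proof}

\begin{lem}[Squaring]\label{square}
Let $(S,\fL,a)$ be a concentration on $J$ at radius $\delta$. Let $b\le a$ satisfy $Lb^{-8}\le D$. Then there is a concentration $(S',\fL',a')$ on $J$ at radius $\delta$ with
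\[
b^2\le a'\le b,\qquad L'\le L\,a'^{-4}.
\]
The same holds if $E_i$ carries an additional cyclic subgroup of order $N_{ij}$.
\end{lem}
\begin{proof}
Start with $(S_0,\fL_0,a_0)=(S,\fL,a)$. As long as $a_j>b$, apply Lemma~\ref{step} with the primes in $[X,2X]$, where $X=a_j^{-3/2}$, and with $g$ the indicator function of $\rho^J_{\fL_j}(S_j)^\delta$. Proposition~\ref{hecke} gives
\[
\langle g,T_qg\rangle\le a_j^2+q^{-1/3}a_j\le2a_j^2 .
\]
So we may take $a_{j+1}=2a_j^2$, with $\mu(S_{j+1})\ge\mu(S_j)^2/4$. By induction,
\[
2a_j=(2a)^{2^j},\qquad\mu(S_j)/4\ge(\mu(S)/4)^{2^j}.
\]
Hence $Q/\mu(S_j)=a_j^{-o(1)}$ uniformly in $j$, and Proposition~\ref{primes} supplies enough primes at every step. Each step multiplies the level by $q\le4a_j^{-3}\le(a_{j+1}/a_j)^{-4}$. Stop at the first $j$ with $a_j\le b$.
\end{proof}

\section{The case of one coordinate.}\label{one}
Fix a level $\fL$. A \emph{matching} of $\sigma E_i$ with $\sigma'E_i$ is an isomorphism of their lattices $H_1(\,\cdot\,,\ZZ)$ which preserves the orientations and the subgroups of order $L$, and under which the two complex structures are at distance at most $2$ in $\HH$. Let $n_i(\sigma,\sigma')$ be the number of matchings.

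\begin{lem}\label{cs}
For all $S$ and $J$,
\[
\mu(S)^2\ll\vol\bigl(\rho^J_\fL(S)^1\bigr)\,\psi(L)^{|J|}\iint_{S\times S}\prod_{i\in J}n_i(\sigma,\sigma')\,d\mu\,d\mu .
\]
\end{lem}
\begin{proof}
Let $K(w,w')$ be the number of $\gamma\in\Gamma_0(L)^J$ with $\dist(w,\gamma w')\le1$, computed on lifts to $\HH^J$. The function $w\mapsto\int_SK(w,\rho^J_\fL(\sigma))\,d\mu$ is supported on $\rho^J_\fL(S)^1$, and its integral is $\asymp\mu(S)\psi(L)^{-|J|}$. By unfolding, the integral of its square is at most a constant times $\psi(L)^{-|J|}$ times the double integral in the statement. Now use the Cauchy--Schwarz inequality.
\end{proof}

Let $\iota\in\End(E_i)$ satisfy $\iota^2=-\Delta$, with $\Delta>0$ prime to $L$. A matching $\gamma$ gives two endomorphisms $\iota,\iota'$ of one lattice, coming from $\sigma E_i$ and $\sigma'E_i$. Put
\[
d(\gamma)=\det(\iota-\iota')=2\Delta(1-\cosh s),
\]
where $s\le2$ is the distance between the complex structures. So $|d(\gamma)|\ll\Delta$. Both endomorphisms act on the subgroup of order $L$ by the same scalar, so $L$ divides $d(\gamma)$. If $d(\gamma)=0$, then $\gamma$ is an isomorphism of elliptic curves. The next lemma is a form of Linnik's basic lemma.

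\begin{lem}\label{linnik}
Let $\cD$ be a set of non-zero multiples of $L$ of size $O(\Delta)$. Consider the triples consisting of two $\cG$-conjugates of $E_i$ and a matching $\gamma$ between them with $d(\gamma)\in\cD$. Their number is
\[
\ll\Delta^\eps\bigl(|\cD|\,\Delta/L\bigr)^{1/2}.
\]
\end{lem}
\begin{proof}
Fix $d<0$. Up to $O(1)$ choices, a triple is determined by the lattice with its endomorphisms $\iota,\iota'$. We have $\iota\iota'+\iota'\iota=d-2\Delta$ and $\det(\iota\iota'-\iota'\iota)=d(4\Delta-d)\ne0$. So $\iota$ and $\iota'$ generate $M_2(\QQ)$, and by the Skolem--Noether theorem the pair is unique up to conjugation. It remains to count homothety classes of lattices stable under a given pair. This is a local problem.

At a prime $p$, the stable classes form a convex subset $\mathcal S$ of the tree of $\mathrm{PGL}_2(\QQ_p)$. If two of them are at distance $j$, then $\iota$ and $\iota'$ are simultaneously triangular modulo $p^j$, so $p^j$ divides the determinant of their commutator. Hence $\mathcal S$ has diameter at most $v=v_p(d(4\Delta-d))$.

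Let $e$ be maximal such that $\iota=s+p^e\theta$ and $\iota'=s'+p^e\theta'$, where $s,s'\in\ZZ_p$ and $\theta,\theta'$ have a common stable lattice. The classes stable under $\theta$ and $\theta'$ form a path: at a vertex with three stable neighbors both would be scalar modulo $p$, against the choice of $e$. Every vertex of $\mathcal S$ is within distance $e$ of this path. Indeed, if $\theta,\theta'$ preserve $\langle b_1,b_2\rangle$ and $p^e\theta,p^e\theta'$ preserve $\langle b_1,p^jb_2\rangle$ with $j\ge e$, then $\theta,\theta'$ preserve $\langle b_1,p^{j-e}b_2\rangle$. Thus $|\mathcal S|\le3(v+1)p^e$, and $|\mathcal S|\le1$ if $v=0$. Since $\iota$ and $\iota'$ have trace zero, $2\iota$ and $2\iota'$ are divisible by $p^e$ on some lattice. So $p^{2e}$ divides $4\Delta$ and $4d$.

Let $w(d)^2$ be the largest square dividing $\gcd(4d,4\Delta)$. We have shown that there are $\ll\Delta^\eps w(d)$ triples with the given $d$. As $L$ is prime to $2\Delta$,
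\[
\sum_{d\in\cD}w(d)^2\ll\sum_{w^2\mid4\Delta}w^2\,\frac{\Delta}{Lw^2}\ll\frac{\Delta^{1+\eps}}L .
\]
The Cauchy--Schwarz inequality finishes the proof.
\end{proof}

Take $\Delta=D_i$, let $\cD$ consist of all possible non-zero values, and add the matchings with $d(\gamma)=0$. Lemmas \ref{cs} and~\ref{linnik} give
\begin{equation}\label{flat}
\mu(S)^2\ll Q^4D_i^\eps\,\vol\bigl(\rho^{\{i\}}_\fL(S)^1\bigr)\qquad\text{if }L\le D_i^{1/2}.
\end{equation}
For $L=1$ this applies to any curve with complex multiplication by an order of $K_i$.

\begin{prop}\label{onecoord}
For fixed $c>0$, there is no concentration on $\{i\}$ with $L\le D_i^{1/2-c}$.
\end{prop}
\begin{proof}
If $a\le D_i^{-c'}$ for a fixed $c'>0$ and $L\le D_i^{1/2}$, then \eqref{flat} gives $\mu(S)^2\ll a^{1/2}$, which is impossible for a concentration. Otherwise $a=D_i^{-o(1)}$, and Lemma~\ref{square} with $b=D_i^{-c/10}$ brings us to the first case.
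\end{proof}

\section{A counting problem for two coordinates.}\label{count}
In this section $E_1$ and $E_2$ are isogenous, with conductors $f_1$ and $f_2$. Put $N=N_{12}$, and let $\langle\varphi,\varphi'\rangle=\deg(\varphi+\varphi')-\deg\varphi-\deg\varphi'$. Choose a reduced basis $\varphi_1,\varphi_2$ of $\Hom(E_1,E_2)$, with Gram matrix $G=(g_{ij})$ and $\Delta=\det G$. A local computation shows that $-\Delta$ is the discriminant of the order of conductor $\operatorname{lcm}(f_1,f_2)$, and that the degree form has content $e=\operatorname{lcm}(f_1,f_2)/\gcd(f_1,f_2)$. Put $h=\sqrt\Delta$, so that $g_{11}=2N$ and $h\le g_{22}\ll h^2/N$.

The endomorphism $\iota=\varphi_1^\vee\varphi_2-\varphi_2^\vee\varphi_1$ of $E_1$ has square $-\Delta$. We use it to define $d(\gamma)$.

\begin{prop}\label{pairs}
Fix $0<\vartheta\le1/1600$. Suppose that $h\to\infty$, $e=h^{o(1)}$, $N\ge h^{4\vartheta}$ and $L=h^{1-\vartheta+o(1)}$. Let $\sigma,\sigma'$ range over $\cG$, and let $\gamma_i$ range over the matchings of $\sigma E_i$ with $\sigma'E_i$, for $i=1,2$. Then the quadruples $(\sigma,\sigma',\gamma_1,\gamma_2)$ give at most $h^{1+o(1)}$ values of $d(\gamma_1)$.
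\end{prop}

The trivial bound is $\Delta/L=h^{1+\vartheta+o(1)}$. Before the proof we attach a matrix to each quadruple.

The two matchings place the $\sigma$-conjugates $\varphi_1,\varphi_2$ and the $\sigma'$-conjugates $\varphi_1',\varphi_2'$ of our basis in one copy of $M_2(\ZZ)$. There the degree is the determinant and $\vee$ is the adjugate. Put
\[
U=(u_{ij})=(\langle\varphi_i,\varphi_j'\rangle),\qquad U^+=U+U^t,\qquad u=u_{12}-u_{21},\qquad
\Phi=\det\begin{pmatrix}G&U\\U^t&G\end{pmatrix}.
\]

\begin{lem}\label{matrix}
The matrix $U$ has the following properties.
\begin{enumerate}
\item $|u_{ij}|\ll\sqrt{g_{ii}g_{jj}}$.
\item $\Phi$ is the square of an integer, and $d(\gamma_1)=2(\Delta-\det U)\pm2\sqrt\Phi$.
\item There is $s\in\ZZ/L\ZZ$ with $U^+\equiv sG$ and $s^2\Delta+u^2\equiv4\Delta$ modulo $L$.
\end{enumerate}
\end{lem}
\begin{proof}
The metrics of area one attached to two complex structures at bounded distance are comparable. So $\varphi_i$ and $\varphi_i'$ have operator norm $O(\sqrt{g_{ii}})$ for the metrics attached to $\sigma$. This gives (1).

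The Gram determinant of $M_2(\ZZ)$ is $1$, so $\Phi$ is a square. The map $\varphi\wedge\varphi'\mapsto\varphi^\vee\varphi'-\varphi'^\vee\varphi$ is, up to a scalar, the projection of $\bigwedge^2M_2(\CC)$ onto an eigenspace of the Hodge star. The bivectors $\varphi_1\wedge\varphi_2$ and $\varphi_1'\wedge\varphi_2'$ have inner product $\det U$ and wedge product $\pm\sqrt\Phi$. Hence $\frac12\langle\iota,\iota'\rangle=\det U\pm\sqrt\Phi$; the scalar is checked by taking $\varphi_i'=\varphi_i$. This gives (2).

Let $l$ divide $L$. Modulo $l$, all four maps send the distinguished line of the source into that of the target, so they are triangular. The pairing of two triangular matrices depends only on their diagonal entries. Taking diagonal entries of the $\sigma$-conjugates identifies $\Hom(E_1,E_2)\otimes\FF_l$ isometrically with a hyperbolic plane, and likewise for $\sigma'$. The homomorphisms that kill the distinguished line of $E_1$ go to the same isotropic line in both cases. So $U\equiv GP$, where $P$ is an isometry of $G$ modulo $l$ that preserves an isotropic line. Such a $P$ has determinant $1$. Hence $U^+\equiv G(P+P^{-1})=(\operatorname{tr}P)\,G$ and $\det U\equiv\Delta$. Since $4\det U=\det U^++u^2$, we get (3).
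\end{proof}

\begin{proof}[Proof of Proposition~\ref{pairs}]
By Lemma~\ref{matrix} it suffices to count the matrices $U$ that satisfy (1) and (3) and have $\Phi$ a square. Note that $L$ is squarefree and prime to $2N\Delta$.

\medskip\noindent\emph{Case 1: $N\le h^{1-1/400}$.}
There are $O(N)$ choices for $u_{11}$. Each determines $s$, and then $u$ modulo $L$ up to $h^{o(1)}$ choices. So for given $u_{11}$ there are at most $h^{2\vartheta+o(1)}$ pairs $(u_{12},u_{21})$, and $u_{22}$ is determined modulo $L$.

Let $\Phi_1$ and $\Phi_2$ be the Gram determinants of $(\varphi_2,\varphi_1,\varphi_1')$ and $(\varphi_1,\varphi_1',\varphi_2')$. They do not involve $u_{22}$. Put $\beta=g_{11}^2-u_{11}^2$. The Desnanot--Jacobi identity reads
\[
(\beta u_{22}+\beta')^2+\beta\,\Phi=\Phi_1\Phi_2,
\]
with $\beta'$ an integer independent of $u_{22}$. For non-zero integers $\beta$ and $n$ of size $h^{O(1)}$, the equation $y_1^2+\beta y_2^2=n$ has $h^{o(1)}$ integer solutions of size $h^{O(1)}$, by the divisor bound in a quadratic algebra. So if $\beta\Phi_1\Phi_2\ne0$, there are $h^{o(1)}$ choices for $u_{22}$. These matrices number at most $Nh^{2\vartheta+o(1)}\le h$.

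The condition $\Phi_1=0$ is equivalent to $(g_{11}u_{21}-g_{12}u_{11})^2+\Delta u_{11}^2=g_{11}^2\Delta$, and $\Phi_2=0$ is the same equation with $u_{12}$ in place of $u_{21}$. So $\beta\Phi_1\Phi_2=0$ leaves only $h^{o(1)}$ values of $u_{11}$. Counting $u_{22}$ trivially, these matrices number at most
\[
h^{2\vartheta+o(1)}\,\frac{h^2}{NL}\le h^{1-\vartheta+o(1)}.
\]

\medskip\noindent\emph{Case 2: $N>h^{1-1/400}$.}
View $(U^+,u)$ as a vector $\mathbf x\in\ZZ^4$ with last coordinate $u$. Its entries are at most $H$, for some $H\asymp h^{1+1/400}$, and $1<H/L\le h^{1/300}$. Expanding the determinant gives
\[
16\,\Phi=(u^2+\det U^+-4\Delta)^2-4\nu,
\]
where $\nu$ is the discriminant of the characteristic polynomial of $G^\vee U^+$. We use this formula to define $16\Phi$ on all of $\ZZ^4$. As $G$ is positive definite, $\nu$ vanishes only if $U^+$ is proportional to $G$. That accounts for at most $e\,h^{1/300+o(1)}$ matrices, which we discard.

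Let $P=L^{1/12}$, and let $p$ run through the primes in $[P,2P]$ not dividing $L$. Let $\xi_p(\mathbf x)$ be the indicator function of the condition that $16\Phi$ be a non-residue modulo $p$, minus its mean over $u$ modulo $p$. If $p\nmid\nu$, then $16\Phi$ is a monic quartic in $u$ which is not a square modulo $p$, and by Weil's bound that mean is at least $1/3$. So at each $\mathbf x$ that we wish to count, $\xi_p\le0$ for all $p$, and $\xi_p\le-1/3$ for all but $O(\log h)$ of the $p$.

Let $\mathcal C\subset(\ZZ/L\ZZ)^4$ be the set defined by Lemma~\ref{matrix}(3); it has at most $L$ elements. Fix a Schwartz function $w\ge0$ which is at least $1$ on $[-1,1]^4$ and whose Fourier transform is supported in $[-1,1]^4$. The number of $\mathbf x$ to be counted is at most
\begin{equation}\label{sieve}
P^{-2+o(1)}\sum_{\mathbf x\bmod L\,\in\,\mathcal C}w(\mathbf x/H)\Bigl(\sum_p\xi_p(\mathbf x)\Bigr)^2 .
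\end{equation}
The terms $\xi_p^2$ contribute at most $(H/L)^4L^{1+o(1)}/P$.

For $p\ne p'$ put $q=pp'$, and write $\mathbf e(y)=\exp(2\pi iy)$. Expand $\xi_p\xi_{p'}$ in the characters $\mathbf e(\mathbf n\cdot\mathbf x/q)$. By Parseval's identity, the absolute values of the coefficients have sum at most $q^2$. Only $\mathbf n$ with $n_4\not\equiv0\bmod q$ occur, because $\xi_p\xi_{p'}$ has mean zero in $u$. Poisson summation gives
\[
\sum_{\mathbf x\bmod L\,\in\,\mathcal C}w\Bigl(\frac{\mathbf x}H\Bigr)\mathbf e\Bigl(\frac{\mathbf n\cdot\mathbf x}q\Bigr)
=\Bigl(\frac HL\Bigr)^4\sum_{\mathbf k\in\ZZ^4}\hat w\Bigl(H\Bigl(\frac{\mathbf k}L-\frac{\mathbf n}q\Bigr)\Bigr)\sum_{\mathbf y\in\mathcal C}\mathbf e\Bigl(\frac{\mathbf k\cdot\mathbf y}L\Bigr).
\]
At most $16$ vectors $\mathbf k$ contribute. For each of them $0<|k_4q-n_4L|<q$, so $\gcd(k_4,L)<q$.

The innermost sum factors over the primes $l\mid L$. Since $-\Delta$ is a non-zero square modulo $l$, the conic $s^2\Delta+u^2=4\Delta$ is parametrized by $u+s\sqrt{-\Delta}\in\FF_l^*$. If $l\nmid k_4$, the factor at $l$ is therefore a Kloosterman or Ramanujan sum, of size at most $2\sqrt l$. Hence the innermost sum is at most $L^{1/2+o(1)}q^{1/2}$.

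It follows that \eqref{sieve} is at most
\[
(H/L)^4L^{o(1)}\bigl(L/P+L^{1/2}P^5\bigr)=(H/L)^4L^{11/12+o(1)}\le h^{0.93+o(1)}.\qedhere
\]
\end{proof}

\section{Ruling out concentration.}\label{rule}
We show by induction on $|I|$ that
\begin{equation}\label{star}
\text{there is no concentration on $I$ with }L/a=m^{o(1)}.
\end{equation}
For $|I|=1$ this follows from Proposition~\ref{onecoord}. So let $|I|\ge2$, and assume \eqref{star} for the proper subsets of $I$.

Call the pair $(L,a)$ \emph{moderate} if $L/a=m^{o(1)}$, or if $|I|=2$ and $L\le\min_{i\in I}D_i^{1/2-c}$ for a fixed $c>0$. In that case no proper subset of $I$ carries a concentration of level $L$ whose last entry is $\asymp a^{1/2}$. This holds by the induction hypothesis or by Proposition~\ref{onecoord}.

\begin{lem}\label{trim}
Let $(S,\fL,a)$ be a concentration on $I$ with $(L,a)$ moderate. After removing at most half of the measure of $S$, the set $A=\rho^I_\fL(S)$ has the following properties.
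\begin{enumerate}
\item All coordinates of its points have height at most $1/a$.
\item For every proper subset $J$ of $I$, all fibers of $A^1\to Y_0(L)^J$ have volume at most $a^{1/2}$.
\end{enumerate}
\end{lem}
\begin{proof}
The $\sigma$ for which $\sigma E_i$ has height more than $1/a$ have measure $o(\mu(S))$. Otherwise they would give a concentration on $\{i\}$ of level $1$.

Let $J$ be non-empty; the empty case is trivial. Let $S_J$ be the set of $\sigma\in S$ such that the fiber of $A^2$ over $\rho_\fL^J(\sigma)$ has volume more than $a^{1/2}$. Over each point of $\rho^J_\fL(S_J)^1$, the fiber of $A^3$ then has volume more than $a^{1/2}$. As $\vol(A^3)\ll a$ by Lemma~\ref{doubling}, we get $\vol(\rho^J_\fL(S_J)^1)\ll a^{1/2}$. Hence $\mu(S_J)=o(\mu(S))$. Remove all these sets. Each non-empty fiber of the new $A^1$ lies in the fiber of the old $A^2$ over $\rho^J_\fL(\sigma)$, for some remaining $\sigma$.
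\end{proof}

We call a concentration \emph{trimmed} if it has the two properties of the lemma.

\begin{lem}\label{boost}
Let $(S,\fL,a)$ be a concentration on $I$. Let $L/a\le L_*\le a^{-O(1)}$, with $(L_*,a)$ moderate, and put $\theta=(|I|+1)/3$. Then there is a concentration $(S',\fL',a')$ on $I$ with
\[
S'\subset S,\qquad L'\asymp L_*,\qquad a'=a\,(L_*/L)^{-\theta+o(1)}.
\]
\end{lem}
\begin{proof}
Fix an integer $K$ so large that $X=\frac12(L_*/L)^{1/(2K)}$ satisfies $X^{2\theta}\le a^{-1/2}$. Then $Q/\mu(S)=X^{o(1)}$ and $L_*\le X^{O(1)}$. We show how to multiply the level by some $q\in[X^2,4X^2]$ and the bound $a$ by $X^{-2\theta+o(1)}$. Doing this $K$ times proves the lemma.

Trim $S$, and put $A=\rho^I_\fL(S)$ and $g=k*1_{A^{3/4}}$. Then $1_{A^{1/2}}\le g\le1_{A^1}$. Decompose $g=\sum_{J\subset I}g_J$ orthogonally, where $g_J$ depends only on the coordinates in $J$ and has mean zero in each of them. The operators $T_q$ respect this decomposition.

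For $J\ne I$, the norm of $g_J$ is at most that of the average of $g$ over the coordinates outside $J$. That average is bounded by $a^{1/2}$ and has integral at most $a$. So $|\langle g_J,T_qg_J\rangle|\le a^{3/2}$.

For $J=I$ we average over $q=ll'$, with $l\ne l'$ among the $X^{1-o(1)}$ primes given by Proposition~\ref{primes}. Use the spectral decomposition of $1_{A^{3/4}}$, whose squared norm is at most $a$. Convolution with $k$ multiplies the component $\pi$ in each coordinate by a scalar that is $O((1+|t_\pi|)^{-1})$. In two of the coordinates apply the Cauchy--Schwarz inequality and Proposition~\ref{hecke}(2). In the others apply Proposition~\ref{hecke}(1). The mean of $|\langle g_I,T_qg_I\rangle|$ is then at most
\[
a\,X^{-2+o(1)}X^{-2(|I|-2)/3}=a\,X^{-2\theta+o(1)}.
\]

By Lemma~\ref{step}(1), a proportion $X^{-o(1)}$ of the pairs $(l,l')$ have $\mu(S')\ge\mu(S)^2/4$. So one of these pairs also has $\langle g,T_qg\rangle\le aX^{-2\theta+o(1)}$. Conclude by Lemma~\ref{step}(2) at radius $1/2$, and Lemma~\ref{doubling}.
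\end{proof}

\begin{proof}[Proof of \eqref{star}]
Let $(S,\fL,a)$ be a concentration on $I$ with $L/a=m^{o(1)}$.

\medskip\noindent\emph{At least three coordinates.}
By Lemma~\ref{square} with $b=\min(a,1/L)$, we may assume $L\le a^{-5}$. Trim, and apply Lemma~\ref{boost} with $L_*=a^{-100}$. As $\theta\ge4/3$, we get $a'\le a^{126}$. Now omit one coordinate. Its height is at most $1/a$, so unit balls in that coordinate have volume $\gg a/\psi(L')$. The unit neighborhood of the projection of $\rho^I_{\fL'}(S')$ therefore has volume $\ll a'\psi(L')/a\le a^{20}$. This contradicts the induction hypothesis.

\medskip
From now on $I=\{1,2\}$ and $D_1\le D_2$. If $K_1=K_2$, we use the notation of Section~\ref{count}, and put $f_0=\gcd(f_1,f_2)$ and $e_2=f_2/f_0$. Then $e\le e_2^2$. After passing to a subsequence, we are in one of four cases.

\medskip\noindent\emph{Distinct fields.}
Suppose $K_1\ne K_2$. Apply Lemma~\ref{square} with $b=D_1^{-1/100}$, so that $L\le D_1^{1/10}$, and trim. Choose an automorphism of $\overline\QQ$ that fixes $K_2$ but not $K_1$. Its commutator with $\sigma\in\Gal(\overline\QQ/R)$ fixes $R$ and $j(E_2)$, and acts on the ring class field of $E_1$ as $\sigma^{\pm2}$. So the stabilizer of $E_2$ in $\cG$ acts on the conjugates of $E_1$ through a subgroup of $\Pic(\End E_1)$ of index $D_1^{o(1)}$.

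For some value of $\sigma E_2$, the conditional measure of $S$ is at least $\mu(S)$. The curves $\sigma E_1$ that occur in $S$ for this value make up a proportion at least $\mu(S)D_1^{-o(1)}=a^{o(1)}$ of the conjugates of $E_1$. By Lemma~\ref{trim}(2), their unit neighborhood in $Y_0(L)$ has volume at most $a^{1/2}$. This contradicts Proposition~\ref{onecoord}.

\medskip\noindent\emph{Distant conductors.}
Suppose $K_1=K_2$ and $e_2\ge D_2^c$, with $c>0$ fixed. Trim $S$. Let $E_0$ be the curve of conductor $f_0$ obtained by multiplying the lattice of $E_2$ by the order of conductor $f_0$. Then $E_2$ is a quotient of $E_0$ by a cyclic subgroup of order $e_2$.

The unit groups of the completed orders of conductors $f_1$ and $f_2$ generate that of conductor $f_0$. So the stabilizer of $E_1$ in $\cG$ fixes $E_0$, and moves $E_2$ through at least $\phi(e_2)/(3Q^2)$ of the $\psi(e_2)$ such quotients of $E_0$; here $\phi$ is Euler's function. This is a proportion $\gg Q^{-3}$.

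By \eqref{flat} for $E_0$ with $L=1$, we may also assume that $\sigma E_0$ has height at most $y=D_2^{c/3}$ for all $\sigma\in S$. Fix the value of $\sigma E_1$. Let $w\in Y_0(L)$ be the point given by $\sigma E_0$, and let $B$ be the set of second coordinates that occur in $S$. Then $\vol(B^1)\le a^{1/2}$, and the conditional measure of $S$ is
\[
\ll Q^3\,\bigl(T_{e_2}(k*1_{B^{1/2}})\bigr)(w)\ll Q^3\bigl(a^{1/2}+e_2^{-1/3}(\psi(L)y)^{1/2}\bigr)\ll Q^3a^{1/2}.
\]
Here we used that $T_{e_2}$ commutes with $k$, and that the automorphic kernel of $k$ at $w$ has squared norm $O(\psi(L)y)$. So $\mu(S)\ll Q^3a^{1/2}$, a contradiction.

\medskip
In the two remaining cases $K_1=K_2$ and $e_2=D_2^{o(1)}$. Hence $D_1$ and $D_2$ are both $h^{2+o(1)}$.

\medskip\noindent\emph{A short isogeny.}
Suppose $N=h^{o(1)}$. Trim $S$, and choose a maximal $1$-separated subset of $A=\rho^I_\fL(S)$. It has $O((\psi(L)/a)^2)=N^{o(1)}$ elements, because $m\le N$. The balls $B_1\times B_2$ of radius $2$ around these elements cover $A^1$, and have total volume $O(a)$ by Lemma~\ref{doubling}. The inverse image of $B_1\times B_2$ under $(\pi_1,\pi_2)\colon Y_0(NL)\to Y_0(L)^2$ has volume
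\[
\langle1_{B_1},T_N1_{B_2}\rangle=\vol(B_1)\vol(B_2)+O(N^{-1/3}).
\]
So the inverse image of $A^1$ has volume $O(a)$. In other words, $S$ is a concentration for the single curve $E_1$ equipped with the additional subgroup $\ker\varphi_1$.

Apply Lemma~\ref{square} to it with $b=D_1^{-1/100}$, and then forget $\ker\varphi_1$. This multiplies the volume by at most $\psi(N)=D_1^{o(1)}$. The result is a concentration on $\{1\}$ of level at most $D_1^{1/10}$, against Proposition~\ref{onecoord}.

\medskip\noindent\emph{No short isogeny.}
Suppose $N\ge h^{4\vartheta}$, with $0<\vartheta\le1/1600$ fixed, and put $\eta=\vartheta/50$. Apply Lemma~\ref{square} with $b=h^{-\eta}$, and trim. Now $L\le h^{9\eta}$, and all heights are at most $h^{2\eta}$. Lemma~\ref{boost} with $L_*=h^{1-\vartheta}$ gives a concentration $(S',\fL',a')$ with $L'\asymp h^{1-\vartheta}$ and $a'\le h^{9\eta+o(1)}/L'$.

We apply Lemma~\ref{cs} to it. By the height bound, $n_2\ll h^{2\eta}$ on $S'\times S'$. If $n_2\ne0$, then for every matching $\gamma_1$ the value $d(\gamma_1)$ lies in the set of $h^{1+o(1)}$ values given by Proposition~\ref{pairs}. Lemma~\ref{linnik} bounds the number of corresponding triples, including those with $d(\gamma_1)=0$, by $h^{1+\vartheta/2+o(1)}$. The curve $E_1$ has $h^{1+o(1)}$ conjugates. Therefore
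\[
\mu(S')^2\le a'L'^2\,h^{2\eta}\,h^{-1+\vartheta/2+o(1)}\le h^{11\eta-\vartheta/2+o(1)}.
\]
This contradicts $\mu(S')=h^{-o(1)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{nc}]
If the statement fails for a sequence of $\kappa$ tending to $0$, we obtain a concentration at radius $\delta$ with $L/(\delta a)=m^{o(1)}$. Apply Lemma~\ref{square} with $b=\min(a,\delta^{4r})$. By Lemma~\ref{doubling}, the unit neighborhood of the new set has volume $\ll\delta^{-2r}a'\le a'^{1/2}$. This contradicts \eqref{star}.
\end{proof}

\section{Producing equidistribution from non-concentration.}\label{equi}
We keep the notation of Section~\ref{galois}.

\begin{prop}\label{rate}
There are $c_1,C_1>0$, depending only on $r$, with the following property. Let $F'$ be a number field of degree at most $Q$, and suppose that $\log m\ge C_1(\log Q)^2$. Then the mean of a bounded Lipschitz function $f$ over the $F'$-conjugates of $z$ differs from $\int f\,d\vol$ by at most
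\[
C_1\bigl(\|f\|_\infty+m^{-c_1}\Lip(f)\bigr)\exp\Bigl(-c_1\frac{\log m}{\log Q}\Bigr).
\]
\end{prop}
\begin{proof}
The orbit over $F'$ is a union of orbits over $F'R$, and conjugate points have the same complexities. So it suffices to treat the orbit of $z$ under a subgroup $\Gamma\subset\cG$ of index at most $Q$. After scaling $f$ and subtracting its mean, we may assume that $|f|\le2$, $\int f\,d\vol=0$ and $\Lip(f)\le m^{c_1}$.

Let $\kappa\le1$ be as in Theorem~\ref{nc}, take $c_1\le\kappa/2$, and put
\[
K=\Bigl\lfloor\frac{\kappa\log m}{100\log Q}\Bigr\rfloor,\qquad a=(2/3)^{K/4}.
\]
If $C_1$ is large, then $K$ exceeds any prescribed multiple of $\log Q$. Also $K\le Q$. By Proposition~\ref{primes} and the pigeonhole principle, there are $K$ disjoint pairs $(l_j,l_j')$ of good primes in $[Q^{40},2Q^{40}]$ whose elements $t_j=\mathrm{Fr}_{\fl_j}\mathrm{Fr}_{\fl_j'}^{-1}$ lie in $\Gamma$. Let $q_j=l_jl_j'$ and $\fL=\prod_j\fl_j\bar\fl_j'$. Then $L\le m^\kappa$.

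Define $f_0=f$, and define $f_j$ on $Y(W,q_1\cdots q_j)^r$ by
\[
f_j=\tfrac12(f_{j-1}\circ\pi_1+f_{j-1}\circ\pi_2).
\]
All $f_j$ have mean zero, are bounded by $2$, and are $m^{c_1}$-Lipschitz. By Proposition~\ref{hecke},
\[
\|f_j\|_2^2=\tfrac12\bigl(\|f_{j-1}\|_2^2+\langle f_{j-1},T_{q_j}f_{j-1}\rangle\bigr)\le\tfrac23\|f_{j-1}\|_2^2 .
\]
So $\|f_K\|_2^2\le4a^4$. By \eqref{translate}, and because the $t_j$ lie in $\Gamma$, the functions $f(\sigma z)$ and $f_K(\tilde\rho_\fL(\sigma))$ have the same mean over $\Gamma$.

Let $S$ be the set of $\sigma\in\Gamma$ with $|f_K(\tilde\rho_\fL(\sigma))|>2a$, and let $\delta=am^{-c_1}$. On $\tilde\rho_\fL(S)^\delta$ we have $|f_K|\ge a$, so this set has volume at most $4a^2$. Forgetting the level $W$ structures gives
\[
\vol\bigl(\rho_\fL(S)^\delta\bigr)\le4W^{3r}a^2\le a .
\]
Moreover $\delta^{-1}\le m^\kappa$ and $Q\le a^{-\kappa/2}$. Theorem~\ref{nc} now gives $\mu(S)\le a^\kappa$, so $S$ has relative measure at most $a^{\kappa/2}$ in $\Gamma$. The mean in question is therefore at most $2a+2a^{\kappa/2}$ in absolute value.
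\end{proof}

\section{End of the proof.}\label{end}
Proposition~\ref{rate} is not yet enough, because $Q$ must exceed $\log D$, and $m$ can be much smaller than that. We remove this difficulty by replacing the most complex coordinates by simpler ones. From now on, implied constants may depend on $n$, $M$ and $F$. We may assume that $m(x)$ is large in terms of these. Put $\eta=4^{-n^2-2}$.

\begin{lem}\label{scales}
For every special $x\in Y(M)^n$ with $m(x)$ large, there is a special $x^*\in Y(M)^n$ with $m(x^*)\ge m(x)$ and $(\log D(x^*))^\eta\le\log m(x^*)$, such that for all bounded Lipschitz $f$,
\[
\Bigl|\int f\,d\mu_x-\int f\,d\mu_{x^*}\Bigr|\ll\frac{\|f\|_\infty+\Lip(f)}{m(x)}.
\]
\end{lem}
\begin{proof}
Put $D=D(x)$, and suppose that $\log m(x)<(\log D)^\eta$. There are at most $n^2$ complexities. So there is $X$, with $\log X=(\log D)^{4^j\eta}$ for some $0\le j\le n^2$, such that no complexity lies in $(X,\exp((\log X)^4)]$. Note that $m(x)<X$ and $\log D\le X$.

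Call an index $i$ \emph{high} if $D_i>X$, and call $i\ne j$ \emph{linked} if $N_{ij}\le X$. We have $N_{ik}\le N_{ij}N_{jk}$ and $D_i\le N_{ij}^2D_j$. Because of the gap, linking generates classes in which any two indices are linked, and an index linked to a high index is high. Choose a set $I$ of representatives for the high classes.

For $i\in I$ choose $\tau_i\in\HH$ above $x_i$. For $j$ in the class of $i$, write $x_j$ as the image of $g_j\tau_i$, where $g_j$ is an integral matrix with $0<\det g_j\le X$. Let $W=M\prod_j\det g_j$. The maps $\tau\mapsto g_j\tau$, together with the constant values $x_j$ for the indices that are not high, define a $1$-Lipschitz morphism
\[
\Psi\colon Y(W)^I\to Y(M)^n .
\]
It sends the image $z$ of $(\tau_i)$ to $x$. It is given by isogenies and changes of level structure, so its Galois conjugates are of the same form. It is defined over a Galois extension $F'$ of $F$ of degree $X^{O(1)}$, generated by $\mu_W$ and the ray class fields of the constant coordinates.

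Let $X'=\exp((\log X)^3)$. Choose distinct primes $\ell_i\in[X',2X']$ for $i\in I$. Let $z'\in Y(W)^I$ be the image of $(\ell_i\sqrt{-1})_i$, and put $x'=\Psi(z')$. Both $m(z)$ and $m(z')$ are at least $X'$.

For $\sigma\in\Gal(\overline\QQ/F)$, the $F'$-orbits of $\sigma x$ and $\sigma x'$ are the images of those of $\sigma z$ and $\sigma z'$ under the same map $\sigma\Psi$. Apply Proposition~\ref{rate} to $f\circ\sigma\Psi$ at both points, with $Q=X^{O(1)}$, and average over $\sigma$. We get
\begin{equation}\label{swap}
\Bigl|\int f\,d\mu_x-\int f\,d\mu_{x'}\Bigr|\ll\frac{\|f\|_\infty+\Lip(f)}X\le\frac{\|f\|_\infty+\Lip(f)}{\exp((\log D)^\eta)}.
\end{equation}

The complexities of $x'$ are $X'^{O(1)}$, so $\log D(x')\le(\log D)^{1/4}$. We claim that $m(x')\ge m(x)$. Complexities that involve no high index are unchanged. If $j$ is in the class of $i\in I$, then $\ell_i$ divides the conductor of $x'_j$, and that of no coordinate outside this class. So the discriminant of $x_j'$, and the degree of any isogeny from $x'_j$ to a coordinate outside the class, exceed $X$.

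Finally let $j\ne j'$ be in one high class. The primitive integral multiple of $g_{j'}g_j^{-1}$ defines a cyclic isogeny between these two coordinates, both for $x$ and for $x'$. Its degree $N_0$ thus satisfies $m(x)\le N_0\le X^2$. An isogeny $x_j'\to x'_{j'}$ of degree $N_1$ that is not a multiple of this one yields a non-integral endomorphism of $x_j'$ of degree $N_0N_1$. Then $4N_0N_1\ge\ell_i^2$, so $N_1>X$. This proves the claim.

Repeat the construction until $(\log D)^\eta\le\log m$ holds. The process stops because $D$ decreases. The numbers $\exp((\log D)^\eta)$ in \eqref{swap} decrease at least geometrically and remain larger than $m(x)$. So the errors have the stated sum.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Take $x^*$ as in Lemma~\ref{scales}, and put $m^*=m(x^*)$. Apply Proposition~\ref{rate} to $x^*$, with $W=M$, $F'=F$ and $Q=(\log m^*)^{1/\eta}$. Its exponential factor is $(m^*)^{-c_1\eta/\log\log m^*}$. This decreases with $m^*$ for large $m^*$, and $m^*\ge m(x)$.
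\end{proof}

\begin{proof}[Proof of Theorem~\ref{upper}]
Keep $x^*$, $m^*$ and $Q$, and take $c$ small in terms of $\kappa$ and $c_1$. Let $f=\max(0,1-2\dist(\,\cdot\,,A)/\delta)$. By Lemma~\ref{scales},
\[
\mu_x(A)\le\int f\,d\mu_{x^*}+O(m^{c-1}).
\]
Put $a=\max\bigl(M^{3n}\vol(A^\delta),(m^*)^{-\kappa}\bigr)$. If $a>Q^{-2/\kappa}$, then Proposition~\ref{rate} gives $\int f\,d\mu_{x^*}\ll a$.

Otherwise, consider one orbit over $FR$ contained in that of $x^*$. Apply Theorem~\ref{nc}, with $L=1$ and radius $\delta/2$, to the set of $\sigma$ that take its base point into $A^{\delta/2}$. It shows that the proportion of this orbit in $A^{\delta/2}$ is at most $Qa^\kappa\le a^{\kappa/2}$. As $f$ is supported on $A^{\delta/2}$, we get $\int f\,d\mu_{x^*}\le a^{\kappa/2}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{hyper}]
By Theorem~\ref{upper}, applied to $A=V^\delta$, it suffices to show that $\vol(V^\delta)\ll d\delta^2$ for $0<\delta\le2$. By Wirtinger's formula, the $(2n-2)$-dimensional hyperbolic volume of $V$ is a constant times the sum of the degrees of its $n$ projections to $\CC^{n-1}$. So it is $O(d)$.

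Let $\tilde V$ be the inverse image of $V$ in $\HH^n$. By Lelong's inequality, a ball of radius $2\delta$ whose center is within distance $\delta$ of $\tilde V$ meets $\tilde V$ in volume $\gg\delta^{2n-2}$. Integrating over the centers in a fundamental domain gives $\vol(V^\delta)\,\delta^{2n-2}\ll d\,\delta^{2n}$.
\end{proof}

The last estimate also shows that a power of $m$ is the most one can hope for. Let $M=1$. The conjugates of $x$ lie on a hypersurface $V$ of degree $m^{1+o(1)}$ at most, defined by a class polynomial or a modular polynomial. The function $\min(1,\dist(\,\cdot\,,V))$ is $1$-Lipschitz and vanishes on these conjugates, and its integral is at least $m^{-1/2-o(1)}$.

\end{document}
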